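\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Oc}{\mathbb O}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\vk}{\varkappa}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Riemannian manifolds are nowhere dense]{Riemannian manifolds are nowhere dense among Alexandrov spaces}
\author{Claude}
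\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the spherical suspension of the Cayley plane lies at a definite Gromov--Hausdorff distance from all closed Riemannian manifolds with sectional curvature at least $-1$, in all dimensions at once. More strongly, it lies at a definite distance from all quotients of such manifolds. Hence Alexandrov geometry is not generated from Riemannian geometry by limits and quotients, and the spaces so generated are nowhere dense. The proof rests on a gap theorem for nonnegatively curved spaces of possibly infinite dimension, which comes from the failure of associativity in the octonions, and on a cup product argument that produces a common critical point of three distance functions. As a further application, the suspension cannot be approximated by orbifolds with a lower curvature bound or by closed nonnegatively curved polyhedra, whatever their dimensions.
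\end{abstract}

\maketitle

\section{Introduction and main results}

How much of Alexandrov geometry comes from smooth manifolds? Manifolds with a lower bound on sectional curvature give rise to singular spaces in two ways, through Gromov--Hausdorff limits and through quotients. Bamler and Cabezas-Rivas \cite{BCR} recently proved Petrunin's smoothing conjecture, which places every closed Euclidean polyhedron of nonnegative curvature among the spaces obtained in this way. For general Alexandrov spaces, the conjecture studied by Kapovitch \cite{Kap05} is that some of them are not limits of $n$-manifolds with a common lower curvature bound, for any fixed $n$. We show that there is an obstruction which persists when the dimension tends to infinity and when quotients are allowed.

Let $Y=\Oc P^2$ be the Cayley plane, scaled so that $1\le\sec\le4$. Its spherical suspension $\Sigma Y$ is a $17$-dimensional Alexandrov space of curvature at least $1$.

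\begin{thm}[\textbf{Non-approximation in all dimensions}]\label{thm:main}
There is a universal constant $\eps>0$ such that
\[
d_{GH}(M,\Sigma Y)\ge\eps
\]
for every closed Riemannian manifold $M$ of any dimension with $\sec_M\ge-1$.
\end{thm}

The point is that $\eps$ does not depend on $\dim M$. Without a dimension bound there is no compactness, blow-up limits are infinite-dimensional, and one cannot argue by induction on the amount of collapse. A bound $\eps(n)>0$ for each $n$ would also leave open whether Riemannian manifolds are dense among all compact Alexandrov spaces.

Our proof does not require $M$ to be close to $\Sigma Y$. It only requires a map that is close to a quotient map, in the following sense.

\begin{defn}
A map $\pi\colon M\to X$ between metric spaces is an \textbf{$\eps$-submetry} if
\begin{enumerate}[label=(\alph*)]
\item $|\pi(q)\pi(q')|\le|qq'|+\eps$ for all $q,q'\in M$;
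\item for all $q\in M$ and $\xi\in X$ there is $q'\in M$ with $|\pi(q')\xi|\le\eps$ and $|qq'|\le|\pi(q)\xi|+\eps$.
\end{enumerate}
\end{defn}

For $\eps=0$ these maps are the submetries. They include Riemannian submersions of complete manifolds and projections to orbit spaces of closed groups of isometries. Gromov--Hausdorff approximations are $\eps$-submetries with small $\eps$. We call the Euclidean cone $\C$ over $Y$ the \emph{Cayley cone}. It is the tangent cone of $\Sigma Y$ at the poles.

\begin{thm}\label{thm:submetry}
Let $X$ be an Alexandrov space whose tangent cone at some point is $\C$, and let $\kappa\in\R$. Then there is $\eps=\eps(X,\kappa)>0$ such that no complete Riemannian manifold of any dimension with $\sec\ge\kappa$ admits an $\eps$-submetry to $X$.
\end{thm}

Let $\mathcal R$ be the class of compact metric spaces $X$ with the following property: there is a number $\kappa$ such that, for every $\eps>0$, some complete Riemannian manifold with $\sec\ge\kappa$ admits an $\eps$-submetry to $X$. For fixed $\kappa$ we write $\mathcal R_\kappa$. This class contains the closed manifolds with $\sec\ge\kappa$, and it is closed under Gromov--Hausdorff limits and under submetries.

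\begin{cor}\label{cor:dense}
Among all compact finite-dimensional Alexandrov spaces of curvature at least $-1$, the complement of $\mathcal R$ is dense, and each $\mathcal R_\kappa$ is nowhere dense. The same holds among spaces of nonnegative curvature.
\end{cor}

The next consequence marks a limit for extensions of the smoothing theorem in \cite{BCR}. It has content even for approximating spaces of dimension $17$, since these may be quotients of manifolds of unbounded dimension.

\begin{cor}\label{cor:orbifold}
There is $\eps>0$ such that the following spaces, in all dimensions, have Gromov--Hausdorff distance at least $\eps$ from $\Sigma Y$:
\begin{enumerate}[label=\textup{(\alph*)}]
\item images under submetries of complete Riemannian manifolds with $\sec\ge-1$;
\item closed Riemannian orbifolds with $\sec\ge-1$;
\item compact Euclidean polyhedral spaces without boundary and with nonnegative curvature.
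\end{enumerate}
\end{cor}

The approximation problem goes back to the beginnings of the theory \cite{BGP}; see \cite{KLP} for a recent account. Without collapse, limits of manifolds are topological manifolds by Perelman's stability theorem, and their iterated spaces of directions are spheres \cite{Kap02}. Collapse removes many of these restrictions. Petersen, Wilhelm and Zhu \cite{PWZ} showed that quotients by compact Lie groups are limits, and Ge and Qian \cite{GQ} recently obtained topological manifolds without PL structure as limits. In the negative direction, \cite{PWZ} contains spaces of curvature at least $1$ which are not limits of manifolds with $\sec\ge k>\frac14$. Guijarro and Kapovitch \cite{GK} proved that $Y$ is not the ideal boundary of an open manifold of nonnegative curvature. The work closest to ours is \cite{Kap05}, where Kapovitch bounded from below the amount of collapse needed to reach spaces such as $\Sigma Y$. The choice of the Cayley plane as a test case is taken from this literature.

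We now outline the proof. The points $y_1,y_2,y_3$ of an orthogonal frame in $Y$ have mutual distance $\sqrt2$ in $\C$. Any two of them are joined by a family of geodesics indexed by the unit octonions. We call the index a \emph{phase}. Three such geodesics bound a flat triangle exactly when their phases satisfy $ab=c$. Suppose that $M$ has almost nonnegative curvature and almost submits to $\C$, and let $b_1,b_2,b_3$ be the corresponding almost convex Busemann functions on $M$.

The first step (Proposition~\ref{prop:critical}) finds a point $x\in M$ that is almost critical for all three functions. The Thom classes of the projective lines polar to $y_1$ and $y_2$ extend across the preimage of the vertex. This follows from a Morse index estimate, which is a dimension-free form of the mechanism in \cite[Theorem~1.1]{Kap05}. The product of the two classes is nonzero on a $16$-disc, and it stays nonzero when the disc is pushed down the gradient of $b_3$. A Lusternik--Schnirelmann argument then gives $x$.

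The second step (Theorem~\ref{thm:gap}) shows that the structure of $\C$ cannot fade out gradually as we zoom in on $x$. At each scale we measure by a \emph{defect} how nearly all phases are realized between three fixed geodesics from $x$. If the defect is small, transport along flat strips produces exact geodesics with a fairly dense set of phases. Such transport is familiar from the soul theorem \cite{CG,Per} and from the diameter rigidity theorem of Gromoll and Grove \cite{GG}. We then try to close up eight flat triangles into an octahedron. This is Reidemeister's closure condition from the theory of webs, and it fails because the octonions are not associative. The failure produces distinct geodesics with the same endpoints, whose phases generate all of $S^7$. So a small defect is zero. The defect is close to zero at scale one. It is bounded below at very small scales, because midpoints in Euclidean space are unique. Continuity gives a contradiction.

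Non-associativity has to enter somewhere, since the cones over $\mathbb CP^2$ and $\mathbb HP^2$ are quotients of Euclidean spaces. Our method uses the exact size of $Y$, and we do not know whether the suspension of a smaller copy of $Y$ belongs to $\mathcal R$. We also do not know the least dimension of an Alexandrov space outside $\mathcal R$, and we do not estimate $\eps$.

Section~\ref{sec:background} collects facts about $\C$ and about comparison geometry. Section~\ref{sec:gap} contains the gap theorem, and Section~\ref{sec:critical} the construction of the critical point. These two sections are independent. They are combined in Section~\ref{sec:proof}.

\section{Background material}\label{sec:background}

A map is \emph{short} if it is $1$-Lipschitz. Geodesics are minimizing and have unit speed, unless they are written with an exponential map.

\subsection{The Cayley cone}

We write $0$ for the vertex of $\C$ and identify $Y$ with the unit sphere of $\C$. Put $|X|=|0X|$ and define $\ip X{X'}$ by
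\[
|XX'|^2=|X|^2+|X'|^2-2\ip X{X'}.
\]
Since $Y$ has diameter $\pi/2$, we have $\ip X{X'}\ge0$.

We use the standard matrix model \cite{Baez,Harvey}. The points of $Y$ are the idempotent Hermitian $3\times3$ octonionic matrices of trace one. The map $ry\mapsto r^2y$ identifies $\C$ with the Hermitian matrices satisfying $X^2=(\tr X)X$ and $\tr X\ge0$, and then $\ip X{X'}^2=\operatorname{Re}\tr(XX')$. Write
\[
X_{jj}=t_j^2,\qquad X_{jk}=t_jt_k\,a_{jk}\quad(j<k),
\]
where $t=(t_1,t_2,t_3)\in[0,\infty)^3$. The \emph{phase} $a_{jk}\in S^7\subset\Oc$ is defined when $t_jt_k>0$. The only constraint is that
\begin{equation}\label{eq:phase}
a_{12}\,a_{23}=a_{13}
\end{equation}
when all three phases are defined. Any two phases determine the third, and the dependence on each is isometric. Let $y_1,y_2,y_3\in Y$ be the diagonal idempotents, so that $t_j=\ip{\cdot}{y_j}$. Let $m_{jk}(a)$ be the point with $t_j=t_k=\frac12$, third coordinate zero, and phase $a$. These are the midpoints between $y_j$ and $y_k$.

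\begin{lemma}\label{lem:model}
\begin{enumerate}[label=\textup{(\alph*)}]
\item $|XX'|\ge|t(X)-t(X')|$. Equality holds if and only if $X$ and $X'$ agree in every phase that is defined for both.
\item The tangent space at a point $ry_k$, $r>0$, is $\R e\oplus\Oc\oplus\Oc$, where $e$ is the radial unit vector. The geodesic from $y_k$ to $y_j$ with phase $a$ has initial direction $(-e+a)/\sqrt2$, with $a$ in the summand belonging to $j$.
\item The isometries fixing $y_1,y_2,y_3$ form the group $\mathrm{Spin}(8)$. It acts on each phase by orthogonal maps, and it is transitive on the triples satisfying \eqref{eq:phase}.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (b) follow from
\[
\ip X{X'}^2=\sum_jt_j^2t_j'^2+2\sum_{j<k}t_jt_kt_j't_k'\,\ip{a_{jk}}{a'_{jk}}.
\]
Part (c) is classical; see \cite{Harvey}.
\end{proof}

The set $\{t_j=0\}\cap Y$ is a projective line, which is a submanifold of codimension $8$. Its Thom class is an element
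\[
\theta_j\in H^8\bigl(\C\setminus\{0\},\{t_j>0\}\bigr).
\]
All homology and cohomology has coefficients in $\mathbb Z_2$.

\subsection{Nonnegatively curved spaces}\label{subsec:cbb}

Let $Z$ be an ultralimit of pointed complete Riemannian manifolds whose lower curvature bounds tend to zero. It is a complete geodesic space of nonnegative curvature, in general not locally compact. The following facts do not involve the dimension; see \cite{AKP}.

\begin{enumerate}[label=\textbf{(F\arabic*)}]
\item The angle of a hinge is at least its comparison angle, and the comparison angle does not increase when the legs are prolonged. Along a geodesic $\gamma$, the function $|q\gamma(s)|^2-s^2$ is concave. The three angles between three geodesics from a point have sum at most $2\pi$. In particular, adjacent angles have sum $\pi$.
\item For directions $\xi_l$ of geodesics from a point and numbers $c_l\ge0$, we have \cite{LS}
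\[
\sum_{l,l'}c_lc_{l'}\cos\angle(\xi_l,\xi_{l'})\ge0.
\]
\item If $b\ge0$ is convex and Lipschitz, then $-b$ has a gradient flow $\Phi_\tau$ consisting of short maps. It fixes the zeros of $b$, and $b(\Phi_\tau q)\le|qz|^2/2\tau$ for every zero $z$.
\end{enumerate}

The maps and functions that we consider on $Z$ are ultralimits of maps and functions on the manifolds. The usual diagonal argument (countable saturation) then gives the following substitute for compactness. Suppose that we have a sequence of configurations, each consisting of countably many points, and that each point stays bounded along the sequence. Then some configuration in $Z$ realizes, along a subsequence, the limits of the mutual distances, of the distances to countably many given points, and of the values of our maps. We call it a \emph{limit}. In particular we may take limits of geodesics.

We need the equality case of hinge comparison in the following form.

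\begin{lemma}\label{lem:hinge}
Let $[pq]$ and $[pq']$ be geodesics whose angle equals the comparison angle. For $0<\lambda\le1$, let $q_\lambda$ and $q'_\lambda$ be their points at distances $\lambda|pq|$ and $\lambda|pq'|$ from $p$. Then there is a geodesic $[q_\lambda q'_\lambda]$ such that the distance from any of its points to any point of $[pq]\cup[pq']$ is at most the corresponding distance in the comparison triangle.
\end{lemma}

\begin{proof}
By monotonicity of comparison angles, all distances between points of the two legs equal the model distances. Let $\lambda<1$ and take any geodesic $[q_\lambda q'_\lambda]$. Its two angles with $[pq]$ at $q_\lambda$ are at least the model angles, and they add up to $\pi$. So they equal the model angles, and hinge comparison gives the bound for points of $[pq]$. The other leg is treated in the same way. For $\lambda=1$, take a limit.
\end{proof}

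\subsection{Generating the unit octonions}

\begin{lemma}\label{lem:loop}
Let $L\subset S^7$ be closed under multiplication. Suppose that $L$ contains four elements at angle less than $\pi/5$ from $1$ whose imaginary parts are linearly independent. Then $L$ is dense.
\end{lemma}

\begin{proof}
We may assume that $L$ is closed. Two non-commuting elements of $L$ lie in a quaternion subalgebra, and there they generate a closed subgroup of $S^3$ contained in $L$. A proper closed subgroup of $S^3$ either lies in the normalizer of a circle or is binary tetrahedral, octahedral or icosahedral. In the first case, its elements at angle less than $\pi/2$ from $1$ commute. In the second case, it has no nontrivial element at angle less than $\pi/5$. So any two of the given elements generate a full group $S^3\subset L$.

Let $V=\{u\in\operatorname{Im}\Oc:\exp(\R u)\subset L\}$. It contains the four imaginary parts. If $u,u'\in V$ are independent, then by the same argument $V$ contains the imaginary part of the quaternion algebra that they generate. Thus $\R\oplus V$ is a subalgebra of dimension at least $5$, and so it is $\Oc$.
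\end{proof}

\section{A gap theorem over the Cayley cone}\label{sec:gap}

\subsection{Assumptions and statement}

Let $Z$ be as in Subsection~\ref{subsec:cbb}, with base point $z$. A \emph{$b$-ray} for a function $b$ is a geodesic ray along which $b$ increases at unit rate. Throughout this section we assume the following, for $j=1,2,3$.

\begin{enumerate}[label=\textbf{(A\arabic*)}]
\item $G\colon Z\to\C$ is short and $G(z)=0$.
\item $b_j\colon Z\to\R$ is convex and $1$-Lipschitz, it satisfies $0\le b_j\le t_j\circ G$, and every point of $Z$ is the origin of a $b_j$-ray.
\item $P_j=e_j(1)$, where $e_j$ is a $b_j$-ray from $z$, and $|P_jP_k|=\sqrt2$ for $k\ne j$.
\end{enumerate}

The set $N_j=\{b_j=0\}$ is closed and convex. Let $\sigma$ be a $b_j$-ray from a point $q$ with $t_j(G(q))=0$. Then $t_j(G(\sigma(s)))\ge s$. By Lemma~\ref{lem:model}(a), equality holds, the other two coordinates are constant along $G\circ\sigma$, and so are the phases. In particular, $G(\sigma(s))=sy_j$ when $q=z$. Hence $G(P_k)=y_k$, and $e_k\subset N_j$ for $k\ne j$. When $q=P_k$, the ray $G\circ\sigma$ has a single phase, which we call the phase of $\sigma$.

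\begin{defn}\label{def:defect}
Let $\N\subset S^7$ be finite. The \textbf{defect} $\D$ of $(Z,G,P_1,P_2,P_3)$ with respect to $\N$ is the infimum of all $d>0$ such that, for each pair $j<k$, there are points $q_a\in Z$, $a\in\N$, with
\[
|q_aP_j|,\ |q_aP_k|\le\tfrac1{\sqrt2}+d,\qquad
|G(q_a)\,m_{jk}(a)|\le d,\qquad
|q_aq_{a'}|\le|a-a'|+d.
\]
\end{defn}

\begin{thm}\label{thm:gap}
There is a universal constant $\eta>0$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If for all $j\ne k$ the phases of the $b_j$-rays from $P_k$ are $\eta$-dense in $S^7$, then $\D=0$ for every $\N$.
\item There is a universal constant $\delta_0>0$ such that the hypothesis of \textup{(i)} holds whenever $\delta\le\delta_0$, the set $\N$ is $\delta$-dense, and $\D\le\delta$.
\end{enumerate}
\end{thm}

We first prove (ii), for an arbitrary fixed $\eta$. The value of $\eta$ is determined afterwards in the proof of (i).

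\subsection{Transport of rays}

\begin{lemma}\label{lem:transport}
Let $q\ne q'$ be points of $N_j$ and let $\sigma$ be a $b_j$-ray from $q$. Then $\sigma$ makes an angle at least $\pi/2$ with every geodesic $[qq']$. If this angle is $\pi/2$, then there is a $b_j$-ray $\sigma'$ from $q'$ with
\[
|\sigma(s)\sigma'(s')|^2\le|qq'|^2+(s-s')^2\qquad\text{for all }s,s'\ge0.
\]
\end{lemma}

\begin{proof}
The function $|q'\sigma(s)|^2-s^2$ is concave. It is nonnegative because $b_j$ is $1$-Lipschitz, so it is nondecreasing. Thus the comparison angle of the hinge formed by $[qq']$ and $\sigma|_{[0,T]}$ is at least $\pi/2$. If the angle is $\pi/2$, then Lemma~\ref{lem:hinge} gives a geodesic $[q'\sigma(T)]$. A limit as $T\to\infty$ is a ray $\sigma'$ satisfying the stated inequality. Finally,
\[
b_j(\sigma'(s'))\ge s-|\sigma(s)\sigma'(s')|,
\]
and letting $s\to\infty$ gives $b_j(\sigma'(s'))\ge s'$.
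\end{proof}

Call $q\in N_j$ \emph{good for} $q'\in N_j$ if every $b_j$-ray from $q$ is perpendicular to every geodesic $[qq']$. The next argument is due to Plaut \cite{Plaut}.

\begin{lemma}\label{lem:generic}
The points that are good for each of finitely many given points are dense in $N_j$.
\end{lemma}

\begin{proof}
Fix $q'$. Let $O_l$ be the set of $q\in N_j$ for which there is $q''\in N_j$ such that the comparison angle of $q'qq''$ at $q$ exceeds $\pi-1/l$. This set is open. It is dense, because it contains the interior points of geodesics in $N_j$ ending at $q'$. For $q\in O_l$, Lemma~\ref{lem:transport} and \textbf{(F1)} show that the angles in question lie in $[\pi/2,\pi/2+1/l]$. Now apply Baire's theorem.
\end{proof}

\subsection{Density of phases}

\begin{proof}[Proof of Theorem~\ref{thm:gap}\textup{(ii)}]
We write $\vk$ for various quantities that depend only on $\delta$ and tend to zero with it. We treat the $b_1$-rays from $P_2$; the other cases differ only in notation. Let $q_a$ be points as in Definition~\ref{def:defect} for the pair $(2,3)$ and $d=2\delta$.

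We first move these points into $N_1$. Let $\Phi_\tau$ be the gradient flow of $-b_1$. It is short and fixes $P_2$ and $P_3$. So $G(\Phi_\tau q_a)$ remains within $\frac1{\sqrt2}+2\delta$ of $y_2$ and of $y_3$. It is therefore $\vk$-close to $m_{23}(\psi_\tau(a))$, where $\psi_\tau(a)$ denotes its phase $a_{23}$. The maps $\psi_\tau\colon\N\to S^7$ depend continuously on $\tau$, the map $\psi_0$ is $\vk$-close to the inclusion, and
\[
|\psi_\tau(a)-\psi_\tau(a')|\le\vk\qquad\text{if }|a-a'|\le4\delta.
\]
Averaging with a partition of unity subordinate to the $2\delta$-balls around $\N$, and normalizing, gives a homotopy of continuous maps $S^7\to S^7$ of degree one. Hence $\psi_\tau(\N)$ is $\vk$-dense for every $\tau$.

Take a limit as $\tau\to\infty$ and use \textbf{(F3)}. We obtain finitely many points $q\in N_1$ with
\[
|qP_2|,\ |qP_3|\le\tfrac1{\sqrt2}+\vk,
\]
whose images are $\vk$-close to $m_{23}(b)$, for a $\vk$-dense set of phases $b$. By Lemma~\ref{lem:generic}, we may assume that they are all good for $P_2$. The same lemma gives a point $p\in N_1$ within $\delta$ of $P_3$ that is good for all of them.

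Fix a $b_1$-ray $\sigma_0$ from $p$. For each $q$, Lemma~\ref{lem:transport} gives a $b_1$-ray $\sigma_1$ from $q$ and then a $b_1$-ray $\sigma_2$ from $P_2$. The points $X_l=G(\sigma_l(1))$ have $t_1\ge1$. They lie within distance $1$ of $G(p)$, $G(q)$ and $y_2$, respectively, and
\[
|X_0X_1|,\ |X_1X_2|\le\tfrac1{\sqrt2}+\vk.
\]
Suppose for a moment that all errors $\vk$ vanish. Then the $t$-coordinates of $X_0,X_1,X_2$ are $(1,0,1)$, $(1,\frac12,\frac12)$ and $(1,1,0)$. The equality case of Lemma~\ref{lem:model}(a) shows that $X_1$ shares its phase $a_{13}$ with $X_0$, its phase $a_{23}$ with $G(q)$, and its phase $a_{12}$ with $X_2$. By \eqref{eq:phase},
\[
a_{12}(X_2)\,b=a_{13}(X_0).
\]
Since bounded closed subsets of $\C$ are compact, this identity holds up to an error $\vk$ in general. Its right-hand side does not depend on $q$, and $b$ ranges over a $\vk$-dense set. So the phases of the rays $\sigma_2$ are $\vk$-dense.
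\end{proof}

\subsection{Edges and triangles}

From now on we assume the hypothesis of Theorem~\ref{thm:gap}(i), with $\eta\le\frac12$.

A \emph{vertex of type $j$} is a point $\gamma(1)$, where $\gamma$ is a $b_j$-ray from $z$. An \emph{edge} is a geodesic of length $\sqrt2$ between vertices of different types $j,k$. The map $G$ sends an edge isometrically to a geodesic from $y_j$ to $y_k$, whose phase we call the phase of the edge. A vertex $Q$ is \emph{rich} if, for some $j$, the phases of the edges from $Q$ to vertices of type $j$ are $\eta$-dense. We then say that $Q$ is rich in direction $j$.

\begin{lemma}\label{lem:edges}
Each $P_k$ is rich in both directions $j\ne k$.
\end{lemma}

\begin{proof}
Let $\sigma$ be a $b_j$-ray from $P_k$ with phase $a$. Since $P_k$ is an interior point of $e_k\subset N_j$, Lemma~\ref{lem:transport} shows that $\sigma$ is perpendicular to $e_k$. It also gives a vertex $Q$ of type $j$ with $|Q\sigma(1)|\le1$ and $|QP_k|\le\sqrt2$. Since $G$ is short, both are equalities, and $|Q\sigma(2)|\ge\sqrt2$.

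The two adjacent angles between $\sigma$ and a geodesic $[\sigma(1)Q]$ are thus at least $\pi/2$, so both are right angles. Lemma~\ref{lem:hinge} gives an edge $[P_kQ]$ whose midpoint lies within $1/\sqrt2$ of $\sigma(1)$. By Lemma~\ref{lem:model}(a), this edge has phase $a$.
\end{proof}

\begin{lemma}\label{lem:triangle}
Let $Q$ be a vertex that is rich in direction $j$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The angle between an edge from $Q$ to a vertex of type $j$ and any other edge from $Q$ equals the angle between their images in $\C$.
\item Given two edges from $Q$ to vertices of different types, these two vertices are joined by an edge such that the three phases satisfy \eqref{eq:phase}.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Consider the geodesics from $Q$ that are mapped isometrically by $G$. For the direction $\xi$ of such a geodesic, let $\bar\xi$ be the direction of its image. Since $G$ is short,
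\begin{equation}\label{eq:angles}
\cos\angle(\xi,\xi')\le\ip{\bar\xi}{\bar\xi'}.
\end{equation}
Let $\xi_0$ be the outward direction of a ray defining $Q$, so that $\bar\xi_0=e$. Let $\xi_1$ be the direction of the first edge, with phase $a_1$, and let $\xi$ be that of the second. By richness, $-a_1$ is a positive combination of the phases of finitely many edges from $Q$ to vertices of type $j$. Call their directions $\xi_2,\dots,\xi_m$. By Lemma~\ref{lem:model}(b), there are numbers $c_l>0$ with $\sum_{l=0}^mc_l\bar\xi_l=0$.

Apply \textbf{(F2)} to the directions $\xi_l$ with weights $c_l$, together with $\xi$ with weight $\lambda>0$. Using \eqref{eq:angles} for the terms without $\lambda$, we get
\[
0\le2\lambda\sum_lc_l\cos\angle(\xi_l,\xi)+\lambda^2.
\]
Letting $\lambda\to0$ gives
\[
\sum_lc_l\cos\angle(\xi_l,\xi)\ge0=\sum_lc_l\ip{\bar\xi_l}{\bar\xi}.
\]
Hence \eqref{eq:angles} is an equality for each pair $(\xi_l,\xi)$.

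(b) Let $Q',Q''$ be the other endpoints. One of them has type $j$, so by (a) the angle at $Q$ is $\pi/3$. Thus $|Q'Q''|\le\sqrt2$, and equality holds because $G$ is short. Apply Lemma~\ref{lem:hinge} with $\lambda=\frac23$ and let $c$ be the midpoint of the resulting geodesic. It corresponds to the centroid of the comparison triangle. So $c$ lies within $\sqrt{2/3}$ of the three vertices and within $1/\sqrt6$ of the midpoints of the two given edges.

By Lemma~\ref{lem:model}(a), we have $t(G(c))=(\frac13,\frac13,\frac13)$, all these bounds are equalities, and $G(c)$ has the phases of the two given edges. The three angles at $c$ between geodesics to the vertices are at least $2\pi/3$, so they all equal $2\pi/3$. Lemma~\ref{lem:hinge} now gives an edge $[Q'Q'']$ whose midpoint lies within $1/\sqrt6$ of $c$. Its phase is the third phase of $G(c)$.
\end{proof}

Lemmas~\ref{lem:edges} and~\ref{lem:triangle}(b) show that every vertex joined by an edge to some $P_k$ is rich. Indeed, we combine that edge with the edges from $P_k$ to vertices of the third type.

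\subsection{Failure of the closure condition}

\begin{proof}[Proof of Theorem~\ref{thm:gap}\textup{(i)}]
By \textbf{(A3)} there are edges $P_1P_2$ and $P_2P_3$. By Lemma~\ref{lem:triangle} they are completed by an edge $P_1P_3$. Using Lemma~\ref{lem:model}(c), we change coordinates in $\C$ so that all three have phase $1$.

Choose edges $Q_1P_2$, $Q_2P_3$ and $P_2Q_3$, where $Q_j$ has type $j$, and let $\alpha$, $\beta$ and $\gamma$ be their phases. Each of these phases may be chosen from an $\eta$-dense set. Repeated use of Lemma~\ref{lem:triangle}(b) gives the following edges.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c}
\text{apex}&\text{given edges}&\text{new edge}&\text{its phase}\\\hline
P_2&Q_1P_2,\ P_2P_3&Q_1P_3&\alpha\\
P_2&P_1P_2,\ P_2Q_3&P_1Q_3&\gamma\\
P_2&Q_1P_2,\ P_2Q_3&Q_1Q_3&\alpha\gamma\\
P_3&P_1P_3,\ Q_2P_3&P_1Q_2&\beta^{-1}\\
P_3&Q_1P_3,\ Q_2P_3&Q_1Q_2&\alpha\beta^{-1}\\
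P_1&P_1Q_2,\ P_1Q_3&Q_2Q_3&\beta\gamma\\
Q_2&Q_1Q_2,\ Q_2Q_3&Q_1Q_3&(\alpha\beta^{-1})(\beta\gamma)
\end{array}
\]
Keep $Q_1$ and $Q_3$ fixed and vary $\beta$. Then the same two vertices are joined by edges with the phases $\alpha\gamma$ and $\phi(\beta)=(\alpha\beta^{-1})(\beta\gamma)$, for an $\eta$-dense set of $\beta$.

Suppose first that $\alpha=\mathbf i$ and $\gamma=\mathbf j$ are the standard quaternion units. For $w\in\Oc$ orthogonal to the quaternions,
\[
d\phi_1(w)=\mathbf i(w\mathbf j)-(\mathbf iw)\mathbf j=2\,\mathbf i(w\mathbf j).
\]
Thus $d\phi_1$ has rank at least $4$. So there are $\beta_1,\dots,\beta_4$ such that the five elements $\alpha\gamma,\phi(\beta_1),\dots,\phi(\beta_4)$ are linearly independent, and the last four are at angle less than $\pi/5$ from the first. This is an open condition on $(\alpha,\gamma,\beta_1,\dots,\beta_4)$. We fix $\eta$ so small that it can be met with phases from any $\eta$-dense sets, and we choose our edges accordingly.

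Change coordinates again so that the edges $Q_1P_2$ and $P_2Q_3$ have phase $1$. Then the edge in the third row also has phase $1$. Let $L_{12},L_{23},L_{13}$ be the sets of phases of all edges between the corresponding pairs of the vertices $Q_1,P_2,Q_3$. These three vertices are rich. So whenever two of the phases in \eqref{eq:phase} lie in their respective sets, the third does as well. Since all three sets contain $1$, they coincide and are closed under multiplication. By Lemma~\ref{lem:loop}, they are dense in $S^7$.

Consider two edges from some $P_k$ to vertices of the same type, with phases $a$ and $a'$. By Lemma~\ref{lem:triangle}(a) and hinge comparison, their endpoints are within $|a-a'|$ of each other, and their midpoints are within $|a-a'|/2$. The phase of the edge $P_1P_2$ is a limit of phases of edges $Q_1P_2$, so $Q_1=P_1$. In the same way $Q_3=P_3$. Hence each pair $P_j,P_k$ is joined by edges with a dense set of phases. This statement does not depend on the coordinates, and the midpoints of these edges show that $\D=0$.
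\end{proof}

\section{A common critical point}\label{sec:critical}

\subsection{Assumptions on the manifolds}\label{subsec:setting}

Suppose that $(M_i,p_i)$ are pointed complete Riemannian manifolds with $\sec\ge-\eps_i$ and $\eps_i\to0$, and that $\pi_i\colon M_i\to\C$ are continuous maps with $\pi_i(p_i)\to0$. We omit the index $i$. The symbol $o(1)$ denotes quantities that tend to zero as $i\to\infty$, uniformly on $B(p,R)$ and on the $R$-ball of $\C$, for each fixed $R$. No assumption is made on $n=\dim M$. We assume:

\begin{enumerate}[label=\textbf{(S\arabic*)}]
\item $|\pi(q)\pi(q')|\le|qq'|+o(1)$.
\item For all $q\in M$ and $X\in\C$ there is a point $q'$, called a \emph{lift} of $X$ from $q$, with $|\pi(q')X|=o(1)$ and $|qq'|\le|\pi(q)X|+o(1)$.
\end{enumerate}

Let $R_i\to\infty$ so slowly that $\eps_iR_i^2\to0$ and the errors in \textbf{(S1)--(S2)} on balls of radius $10R_i$ are at most $\eta_i\to0$. For $y\in Y$, put
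\[
S_y=\{q\in\bar B(p,3R_i):|\pi(q)\,(R_iy)|\le\eta_i\},\qquad
b_y=R_i-\dist(\cdot,S_y),
\]
and write $b_j=b_{y_j}$. A \emph{$y$-direction} at $q$ is the initial direction of a shortest geodesic from $q$ to $S_y$. From \textbf{(S1)--(S2)} we get
\begin{equation}\label{eq:b}
b_y=\ip{\pi(\cdot)}y+o(1).
\end{equation}
Let $w$ be a $y$-direction and $w'$ a $y'$-direction at $q$. Toponogov's theorem gives
\begin{align}
\ip w{w'}&\le\ip y{y'}+o(1),\label{eq:obtuse}\\
b_y(\exp_qv)&\ge b_y(q)+\ip wv-o(1)\,|v|^2\qquad\text{for bounded }v\in T_qM.\label{eq:convex}
\end{align}

The aim of this section is the following result.

\begin{prop}\label{prop:critical}
Fix $T\ge16$. For all large $i$ there is $x\in B(p,T+10)$ with $|\pi(x)|=o(1)$ such that, for $j=1,2,3$, the convex hull of the $y_j$-directions at $x$ contains a vector of length at most $2/\sqrt T$.
\end{prop}

\subsection{Smoothing the distance functions}

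We need a smoothing that records the spread of the $y$-directions in the Hessian. For a probability measure $\mu$ on $T_qM$ with mean $\bar w$, let $\Cov\mu$ be the quadratic form $v\mapsto\int\ip{w-\bar w}v^2\,d\mu(w)$.

\begin{lemma}\label{lem:smooth}
Fix $R$ and $y$. For large $i$ and every $r>0$, there is a smooth function $\tilde b_y$ on $B(p,R)$ with the following properties. For each $q\in B(p,R)$ there is a probability measure $\mu_q^y$ on $T_qM$, supported in the $r$-neighborhood in $TM$ of the set of $y$-directions, whose mean $\bar w_y$ satisfies
\[
|\tilde b_y-b_y|\le r,\qquad|\nabla\tilde b_y-\bar w_y|\le r,\qquad
\Hess\tilde b_y\ge n\Cov\mu^y_q-o(1).
\]
The term $o(1)$ does not depend on $r$.
\end{lemma}

\begin{proof}
Let $w$ be a $y$-direction at a point $q_0\in\bar B(p,R)$, let $\gamma$ be the corresponding geodesic, and put $\ell=R_i/2$. The function
\[
\varphi_w=b_y(q_0)+\ell-|\cdot\,\gamma(\ell)|-R_i^{-1}|\cdot\,q_0|^2
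\]
satisfies $\varphi_w\le b_y-R_i^{-1}|\cdot\,q_0|^2$, with equality at $q_0$, and $\nabla\varphi_w(q_0)=w$. The point $q_0$ is not in the cut locus of $\gamma(\ell)$, and the set of all such $w$ is compact. So there is a radius $r'>0$, independent of $w$, such that on $B(q_0,r')$ the function $\varphi_w$ is smooth, its Hessian is at least $-o(1)$, and its gradient is $r$-close to $w$ in $TM$. We may take $r'<\min\{r,1\}$.

Choose finitely many such functions $\varphi_l$, with base points $q_l$, so that every point of $\bar B(p,R)$ lies in some ball $B(q_l,r'/2)$ and satisfies $\varphi_l>b_y-r'^2/8R_i$ for that index. Let $\chi_l$ be a cutoff function supported in $B(q_l,r')$ and equal to one on $B(q_l,r'/2)$. Put
\[
\tilde b_y=\Lambda^{-1}\log\sum_l\chi_le^{\Lambda\varphi_l},
\]
and let $\mu_q^y$ give to the vector $\nabla\varphi_l(q)$ a weight $\mu_l$ proportional to $\chi_le^{\Lambda\varphi_l}(q)$. Where $\chi_l$ is not locally constant, we have $\varphi_l\le b_y-r'^2/4R_i$. So the terms involving derivatives of the cutoffs are exponentially small as $\Lambda\to\infty$. Up to these terms,
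\[
\nabla\tilde b_y=\sum_l\mu_l\nabla\varphi_l,\qquad
\Hess\tilde b_y=\sum_l\mu_l\Hess\varphi_l+\Lambda\Cov\mu^y_q.
\]
It remains to take $\Lambda\ge n$ sufficiently large.
\end{proof}

We apply this lemma to finitely many $y$, with $r=o(1)$ sufficiently small depending on $i$. By compactness, \eqref{eq:obtuse} then holds for all vectors in the supports of $\mu_q^y$ and $\mu_q^{y'}$. In particular,
\begin{equation}\label{eq:gradients}
\ip{\nabla\tilde b_j}{\nabla\tilde b_k}\le o(1)\qquad(j\ne k).
\end{equation}

\subsection{Extension of the Thom classes}

Fix $R$ and put
\[
B=B(p,R),\qquad B^+=B\cap\{|\pi|>1\},\qquad U_j=B\cap\{t_j\circ\pi>1\}.
\]
The next lemma fails if $M$ is replaced by $\C$ itself. It is one of the two places where smoothness is essential; the other is the end of the proof of Theorem~\ref{thm:submetry}.

\begin{lemma}\label{lem:extension}
For large $i$, the class $\pi^*\theta_j\in H^8(B^+,U_j)$ is the restriction of a class $u_j\in H^8(B,U_j)$.
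\end{lemma}

\begin{proof}
The obstruction lies in $H^9(B,B^+)$. Its value on a relative $9$-cycle $c$ is the value of $\pi^*\theta_j$ on $\partial c$. So it suffices to deform $c$, fixing the points of $B^+$, into a region where $\pi\ne0$.

Since $\dim Y=16>9$, we can choose $\varrho>0$ and a maximal $3\varrho$-separated subset $F\subset Y$, for the metric of $\C$, that has more elements than any $\varrho$-separated subset of the ball of radius $2$ in $\R^9$. We take $\varrho$ small, so that $F$ is not contained in a projective line. The function $f_0=\sum_{y\in F}\exp\ip{\cdot}y$ on $\C$ then has a strict minimum $|F|$ at the vertex and increases along rays. Fix $a$ with
\[
|F|<a<\min_{|X|\ge1}f_0(X).
\]
Choose $\kappa>0$ so small that, with $R'=R+\sqrt{a/\kappa}+2$,
\[
4\sqrt\kappa<\varrho/2,\qquad\kappa(2R'+1)<(a-|F|)/2.
\]
On $B(p,R')$ put
\[
f=\sum_{y\in F}\exp\tilde b_y=f_0\circ\pi+o(1),\qquad h=f-\kappa\rho.
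\]
Here $\rho$ is a smoothing of $|p\,\cdot|^2$ as in \cite{GW}, with $|\rho-|p\,\cdot|^2|\le1$, $|\nabla\rho|\le2R'+1$ and $\Hess\rho\le3$. For large $i$ we have $f>a$ on $B^+$, and $\pi\ne0$ on $\{f\ge a\}$.

We claim that at each point of $\{f\le a\}$, the form $\Hess h$ has at least $10$ positive eigenvalues. By Lemma~\ref{lem:smooth},
\[
\Hess h\ge\frac12\sum_{y\in F}\bigl(\bar w_y\otimes\bar w_y+n\Cov\mu^y_q\bigr)-4\kappa.
\]
Suppose that $\Hess h\le0$ on a subspace $E\subset T_qM$ of codimension at most $9$. Let $w^E$ denote the projection of $w$ to $E$. For each $y$ we get $|\bar w_y^E|^2\le8\kappa$ and $\tr_E\Cov\mu_q^y\le8\kappa$. So the support of $\mu_q^y$ contains a vector $w_y$ with $|w_y^E|\le4\sqrt\kappa<\varrho/2$. By \eqref{eq:obtuse}, the vectors $w_y$ are $(3\varrho-o(1))$-separated. Their projections to $E^\perp$ are therefore $\varrho$-separated. This contradicts the choice of $F$ and proves the claim.

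Next, $h$ increases along its gradient flow. So a trajectory starting in $B$ stays in a compact subset of $B(p,R')$ for as long as $f<a$. At a point $q$ with $f(q)=a$, a lift of the vertex from $q$ is at distance at most $1+o(1)$ and has $f=|F|+o(1)$. Since $\Hess f\ge-o(1)$ on bounded sets, it follows that $|\nabla f|(q)\ge a-|F|-o(1)$. (Here we take the smoothings to be defined on $B(p,R'+2)$.) By the choice of $\kappa$, we get $\ip{\nabla h}{\nabla f}>0$ on $\{f=a\}$.

These properties survive a $C^2$-small perturbation, so we may assume that $h$ is a Morse function. Each trajectory starting in $B\cap\{f<a\}$ either reaches $\{f=a\}$ transversally or converges to a critical point. By the claim, the trajectories of the second kind lie in finitely many immersed submanifolds of codimension at least $10$. After a small perturbation, the $9$-chain $c$ misses them. Flowing each point of $c\cap\{f<a\}$ until it reaches $\{f=a\}$ gives the required deformation.
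\end{proof}

\subsection{The cup product argument}

Let $D=\{v=(v_1,v_2)\in\Oc\oplus\Oc:|v_1|,|v_2|\le3\}$ and $\partial_jD=\{|v_j|=3\}$. Define $\Theta\colon D\to\C$ by $\Theta(v)=\exp_{3y_3}v$. The point $\Theta(v)$ has $t=(|v_1|,|v_2|,3)$ and $a_{j3}=v_j/|v_j|$. Thus $\Theta^*\theta_j$ generates $H^8(D,\partial_jD)$, and the product of these two classes generates $H^{16}(D,\partial D)$.

\begin{lemma}\label{lem:disc}
There is a continuous map $\iota\colon D\to B(p,8)$ such that $\pi\circ\iota$ is $o(1)$-close to $\Theta$.
\end{lemma}

\begin{proof}
Let $q$ be a lift of $3y_3$ from $p$. For $v\in D$, let $w(v)\in T_qM$ be a shortest vector such that $\exp_qw(v)$ is a given lift of $\Theta(v)$ from $q$. Then $|w(v)|=|v|+o(1)$. The geodesic from $3y_3$ to $\Theta(v)$ is unique, so by \textbf{(S1)} the curve $\pi(\exp_qsw(v))$, $s\in[0,1]$, is $o(1)$-close to $\Theta(sv)$. Comparing angles at a small fixed scale, and then letting this scale tend to zero, we get
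\[
\ip{w(v)}{w(v')}\le\ip v{v'}+o(1).
\]
Let $E_1,\dots,E_{16}$ be an orthonormal basis of $\Oc\oplus\Oc$. The inequality gives first $w(-E_l)=-w(E_l)+o(1)$, and then $\ip{w(v)}{w(E_l)}=\ip v{E_l}+o(1)$. Hence $w(v)$ is $o(1)$-close to the linear map $A(v)=\sum_l\ip v{E_l}\,w(E_l)$. Put $\iota(v)=\exp_qA(v)$. Toponogov's hinge theorem, in which only one leg has to be minimizing, shows that $\iota(v)$ is $o(1)$-close to $\exp_qw(v)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:critical}]
Take $R=2T+10$ in Lemma~\ref{lem:extension}. By Lemma~\ref{lem:disc}, for large $i$ we have $\iota(D)\subset B^+$, $\iota(\partial_jD)\subset U_j$, and $\iota^*u_j=\Theta^*\theta_j$ for $j=1,2$.

Let $\Phi_\tau$ be the flow of $-\nabla\tilde b_3$, and let $\Psi^j_\tau$ be the flow of $\nabla\tilde b_j$. They have speed at most $1+o(1)$. For $j=1,2$ put
\[
F_j=\Psi^j_T\circ\Phi_T\circ\iota\colon D\to B.
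\]
On $\iota(\partial_jD)$ we have $\tilde b_j=3+o(1)$. This function increases along $\Psi^j$, and by \eqref{eq:gradients} it decreases by at most $o(1)$ along $\Phi$. So $F_j$ is homotopic to $\iota$ as a map of pairs $(D,\partial_jD)\to(B,U_j)$. Therefore the product
\[
F_1^*u_1\smile F_2^*u_2\in H^{16}\bigl(D,F_1^{-1}(U_1)\cup F_2^{-1}(U_2)\bigr)
\]
restricts to the generator of $H^{16}(D,\partial D)$. In particular, there is $v\in D$ with $F_1(v)\notin U_1$ and $F_2(v)\notin U_2$. Let $\tilde x=\Phi_T(\iota(v))$.

Since $\Hess\tilde b_j\ge-o(1)$, the squared speed increases by at most $o(1)$ along $\Phi$, and it decreases by at most $o(1)$ along $\Psi^j$. Recall from \eqref{eq:b} that $\tilde b_j\ge-o(1)$. Along $\Phi$, the function $\tilde b_3$ starts at $3+o(1)$. Along $\Psi^j$, the function $\tilde b_j$ ends below $1+o(1)$. It follows that
\[
T\,|\nabla\tilde b_j|^2(\tilde x)\le3+o(1)\qquad(j=1,2,3).
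\]

Now fix a large $i$ and let the parameter $r$ of Lemma~\ref{lem:smooth} tend to zero. Along a subsequence, $\tilde x$ converges to a point $x\in B(p,T+10)$. The measures $\mu_{\tilde x}^{y_j}$ converge to measures on the $y_j$-directions at $x$, whose means have length at most $2/\sqrt T\le\frac12$.

Finally, $\pi(x)$ is at distance $t_j(\pi(x))$ from the set $\{t_j=0\}$. Lift a nearest point of this set from $x$, and average \eqref{eq:convex} over the limit measure. This gives $b_j(x)\le\frac12b_j(x)+o(1)$. By \eqref{eq:b}, all three coordinates of $\pi(x)$ are $o(1)$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

We continue with the assumptions of Subsection~\ref{subsec:setting} and show that they are contradictory.

Apply Proposition~\ref{prop:critical} with $T=T_i\to\infty$. If $T_i$ grows slowly enough, then \textbf{(S1)--(S2)} and \eqref{eq:b}--\eqref{eq:convex} hold uniformly on balls of any fixed radius around $x=x_i$. From now on, $o(1)$ refers to these balls. There are probability measures on the $y_j$-directions at $x$ whose means have length $o(1)$. Averaging \eqref{eq:convex} gives
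\begin{equation}\label{eq:minimum}
b_j(q)-b_j(x)\ge-o(1)\,|xq|.
\end{equation}
The average of $\ip{w_1}{w_2}+\ip{w_1}{w_3}+\ip{w_2}{w_3}$ over the product of the three measures is $o(1)$. By \eqref{eq:obtuse}, each of the three terms is at most $o(1)$. So we can choose $y_j$-directions $w_j$ at $x$ with
\begin{equation}\label{e:frame}
\ip{w_j}{w_k}=o(1)\qquad(j\ne k).
\end{equation}
Put $e_j(s)=\exp_x(sw_j)$.

To read off phases at small scales, we expand back to scale one. Let $\Psi_\tau$ be the gradient flow of $\frac12|x\,\cdot|^2$; see \cite{Pet}. For $0<s\le1$ define
\[
G_s=\pi\circ\Psi_{\log(1/s)}\colon M\to\C.
\]
This map is continuous jointly in $s$ and the point, and $G_s(x)=\pi(x)$.

\begin{lemma}\label{lem:scale}
For each fixed $L$, uniformly in $s\in(0,1]$ and $q,q'\in B(x,Ls)$,
\[
|G_s(q)G_s(q')|\le\frac{|qq'|}s+o(1),\qquad
\frac{b_j(q)-b_j(x)}s\le t_j(G_s(q))+o(1).
\]
\end{lemma}

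\begin{proof}
We have $|x\Psi_\tau(q)|\le e^\tau|xq|$, and the function $f=\frac12|x\,\cdot|^2$ is $(1+\eps_ir^2)$-concave on $B(x,r)$. By the distance estimate for gradient flows, $\Psi_{\log(1/s)}$ is Lipschitz on $B(x,Ls)$ with constant
\[
\exp\int_0^{\log(1/s)}\bigl(1+4\eps_iL^2s^2e^{2\tau}\bigr)\,d\tau\le s^{-1}e^{2\eps_iL^2}.
\]
Together with \textbf{(S1)}, this gives the first inequality.

Let $\alpha(\tau)=\Psi_\tau(q)$ and let $w$ be a $y_j$-direction at $\alpha(\tau)$. By the first variation formula, $df(w)=-\ip wv$ for some shortest vector $v$ with $\exp v=x$. Using \eqref{eq:convex}, we obtain for almost all $\tau$
\[
\frac d{d\tau}b_j(\alpha)\ge\ip{\nabla f}w\ge df(w)\ge b_j(\alpha)-b_j(x)-o(1)\,e^{2\tau}|xq|^2.
\]
Integration up to $\tau=\log(1/s)$ gives
\[
b_j(\Psi_{\log(1/s)}q)-b_j(x)\ge\frac{b_j(q)-b_j(x)}s-o(1)\,L^2.
\]
Now use \eqref{eq:b} and $b_j(x)=o(1)$.
\end{proof}

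Fix a nonprincipal ultrafilter and any sequence $s_i\in(0,1]$. Consider the ultralimit $(Z,z)$ of the manifolds $(M,x)$ with distances divided by $s_i$. Let $G$, $b_j$ and $P_j$ be the ultralimits of $G_{s_i}$, of $(b_j-b_j(x))/s_i$, and of $e_j(s_i)$. We check that these data satisfy \textbf{(A1)--(A3)}.

Lemma~\ref{lem:scale} and \eqref{eq:minimum} give \textbf{(A1)} and $0\le b_j\le t_j\circ G$. Shortest geodesics to $S_{y_j}$ give $b_j$-rays from every point. By \eqref{eq:convex}, $b_j$ is convex along ultralimits of geodesics. This suffices, since an interior subsegment of a geodesic in $Z$ is the unique geodesic between its endpoints. Finally, $|P_jP_k|\le\sqrt2$ by \eqref{e:frame} and hinge comparison, and $|P_jP_k|\ge\sqrt2$ because $G$ is short.

\begin{proof}[Proof of Theorem~\ref{thm:submetry}]
If the theorem fails, there are manifolds $M_i$ with $\sec\ge\kappa$ and $\frac1i$-submetries $M_i\to X$. Rescale by $\sqrt i$ and compose with pointed Gromov--Hausdorff approximations from the rescaled spaces $X$ to $\C$. We obtain maps $\pi_i$ satisfying \textbf{(S1)--(S2)}. The matrix model exhibits $\C$ as a closed contractible absolute neighborhood retract in $\R^{27}$, hence as a retract. So we can make $\pi_i$ continuous by averaging with a fine partition of unity and retracting. This puts us in the situation above.

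Fix $\delta=\min\{\delta_0,10^{-3}\}$ and a finite $\delta$-dense set $\N\subset S^7$. Let $\D_i(s)$ be the defect of
\[
\bigl(s^{-1}M,\;G_s,\;e_1(s),e_2(s),e_3(s)\bigr)
\]
with respect to $\N$. For large $i$, it is the minimum of a continuous function of finitely many points in $\bar B(x,3s)$. Hence it is continuous in $s\in(0,1]$. For any sequence $s_i$, the ultralimit of $\D_i(s_i)$ is the defect of the limiting data.

\emph{Scale one.} For $s_i=1$, the limit map $G$ is a submetry and $b_j=t_j\circ G$. Given $j\ne k$ and $a\in S^7$, lift from $P_k$ the point of $\C$ with $t_j=t_k=1$, third coordinate zero, and phase $a$. We get a geodesic of length one along which $b_j$ increases by one. It extends to a $b_j$-ray of phase $a$. By Theorem~\ref{thm:gap}(i), $\D_i(1)\to0$ along the ultrafilter.

\emph{Very small scales.} Fix a large $i$ and let $s\to0$. The rescaled manifold converges to $\R^n$, and the points $e_1(s),e_2(s)$ converge to $w_1,w_2$. The set of points within $\frac1{\sqrt2}+2\delta$ of both $w_1$ and $w_2$ has diameter less than $\frac14$, by \eqref{e:frame}. On the other hand, $\N$ contains $a,a'$ with $\ip a{a'}\le0$, and then $|m_{12}(a)\,m_{12}(a')|>\frac12$. By Lemma~\ref{lem:scale}, it follows that $\D_i(s)>\delta$ for all sufficiently small $s$.

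By continuity, for almost all $i$ with respect to the ultrafilter there is $s_i$ with $\D_i(s_i)=\delta$. The corresponding limit has defect exactly $\delta$. By Theorem~\ref{thm:gap}, its defect is zero. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:orbifold}]
The composition of a submetry with a Gromov--Hausdorff approximation is an $\eps$-submetry with small $\eps$. So Theorem~\ref{thm:main} and part (a) of the corollary follow from Theorem~\ref{thm:submetry} for $X=\Sigma Y$.

A closed orbifold with $\sec\ge-1$ is the base of a submetry from its orthonormal frame bundle, which is a closed manifold. Give the bundle the connection metric with sufficiently small bi-invariant fibers. Then its curvature is at least $-2$, by the local computation in \cite[\S2]{FY}. Theorem~\ref{thm:submetry} with $\kappa=-2$ gives (b). By \cite[Theorem~1.1]{BCR}, the spaces in (c) of dimension at least two are limits of closed orbifolds of nonnegative curvature. Those of lower dimension are manifolds. So (c) follows from (b).
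\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
Let $X$ be a compact Alexandrov space of curvature at least $-1$, or at least $0$. The products $X\times\lambda\Sigma Y$ have the same curvature bound and converge to $X$ as $\lambda\to0$. Each of them admits a submetry to $\lambda\Sigma Y$. By Theorem~\ref{thm:submetry}, none of them belongs to $\mathcal R$. So the complement of $\mathcal R$ is dense. Since $\mathcal R_\kappa$ is closed, it is nowhere dense.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKP} S.~Alexander, V.~Kapovitch, A.~Petrunin, \emph{Alexandrov geometry: foundations}, Grad. Stud. Math. 236, Amer. Math. Soc., 2024.

\bibitem{Baez} J.~Baez, \emph{The octonions}, Bull. Amer. Math. Soc. 39 (2002), 145--205.

\bibitem{BCR} R.~Bamler, E.~Cabezas-Rivas, \emph{Smoothing polyhedral spaces via Ricci flow}, arXiv preprint, September 2026.

\bibitem{BGP} Yu.~Burago, M.~Gromov, G.~Perelman, \emph{A.\,D.~Alexandrov spaces with curvature bounded below}, Russian Math. Surveys 47 (1992), no.~2, 1--58.

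\bibitem{CG} J.~Cheeger, D.~Gromoll, \emph{On the structure of complete manifolds of nonnegative curvature}, Ann. of Math. 96 (1972), 413--443.

\bibitem{FY} K.~Fukaya, T.~Yamaguchi, \emph{The fundamental groups of almost nonnegatively curved manifolds}, Ann. of Math. 136 (1992), 253--333.

\bibitem{GQ} J.~Ge, C.~Qian, \emph{Collapse to nonsmoothable manifolds under lower sectional and positive Ricci curvature bounds}, arXiv:2610.05117.

\bibitem{GW} R.~Greene, H.~Wu, \emph{On the subharmonicity and plurisubharmonicity of geodesically convex functions}, Indiana Univ. Math. J. 22 (1973), 641--653.

\bibitem{GG} D.~Gromoll, K.~Grove, \emph{A generalization of Berger's rigidity theorem for positively curved manifolds}, Ann. Sci. \'Ecole Norm. Sup. 20 (1987), 227--239.

\bibitem{GK} L.~Guijarro, V.~Kapovitch, \emph{Restrictions on the geometry at infinity of nonnegatively curved manifolds}, Duke Math. J. 78 (1995), 257--276.

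\bibitem{Harvey} F.\,R.~Harvey, \emph{Spinors and calibrations}, Academic Press, 1990.

\bibitem{Kap02} V.~Kapovitch, \emph{Regularity of limits of noncollapsing sequences of manifolds}, Geom. Funct. Anal. 12 (2002), 121--137.

\bibitem{Kap05} V.~Kapovitch, \emph{Restrictions on collapsing with a lower sectional curvature bound}, Math. Z. 249 (2005), 519--539.

\bibitem{KLP} V.~Kapovitch, N.~Lebedeva, A.~Petrunin, \emph{Lectures on Alexandrov spaces with curvature bounded below}, arXiv:2607.12842.

\bibitem{LS} U.~Lang, V.~Schroeder, \emph{Kirszbraun's theorem and metric spaces of bounded curvature}, Geom. Funct. Anal. 7 (1997), 535--560.

\bibitem{Per} G.~Perelman, \emph{Proof of the soul conjecture of Cheeger and Gromoll}, J. Differential Geom. 40 (1994), 209--212.

\bibitem{PWZ} P.~Petersen, F.~Wilhelm, S.-H.~Zhu, \emph{Spaces on and beyond the boundary of existence}, J. Geom. Anal. 5 (1995), 419--426.

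\bibitem{Pet} A.~Petrunin, \emph{Semiconcave functions in Alexandrov's geometry}, Surv. Differ. Geom. 11 (2007), 137--201.

\bibitem{Plaut} C.~Plaut, \emph{Spaces of Wald--Berestovskii curvature bounded below}, J. Geom. Anal. 6 (1996), 113--134.

\end{thebibliography}

\end{document}
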